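\documentclass[12pt]{amsart}
\title[Carpet groups inside hyperbolic groups]{Hyperbolic groups without local cut points contain carpet groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{20F67, 30L10}

\usepackage{amsmath, amssymb, amsthm}
\renewcommand\H{{\mathbb H}}
\newcommand\hC{{\hat{\mathbb C}}}
\newcommand\dee{\partial_\infty}
\newcommand\cH{{\mathcal H}}
\newcommand\no{\noindent}
\DeclareMathOperator{\diam}{diam}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\begin{abstract}
Let $G$ be a hyperbolic group whose boundary at infinity is connected and has no local cut points. We prove that $G$ contains a quasi-isometrically embedded copy of the fundamental group of a compact hyperbolic 3-manifold with non-empty totally geodesic boundary. Thus $\dee G$ contains a quasisymmetric copy of a round Sierpi\'nski carpet that is the limit set of a Kleinian group. One explicit sequence of reflection groups serves for all $G$.

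This gives an excluded minor theorem for hyperbolic groups without 2-torsion, in which the minors are Coxeter groups on complete graphs. Such a group excludes the Coxeter groups on $K_4$ exactly when its conformal dimension is at most one. It excludes those on $K_5$ exactly when it is built from virtually Kleinian pieces by elementary splittings. In all remaining cases it contains Coxeter groups on every $K_d$.
\end{abstract}

\maketitle

\section{Preliminaries}

\no
A \emph{continuum} is a non-empty compact connected set. A space is \emph{planar} if it is homeomorphic to a subset of the sphere $\hC$. Graphs are finite and simple unless stated otherwise, and $K_d$ is the complete graph on $d$ vertices. We refer to~\cite{MT} for graph minors and graphs on surfaces.

\subsection{Metric spaces}
A metric space is \emph{doubling} if every ball is covered by a bounded number of balls of half the radius. A complete connected metric space $X$ with more than one point is \emph{annularly linearly connected} if there is $L\ge1$ with the following property. Any two points of an annulus $\{r\le d(p,\cdot)\le 2r\}$ can be joined by an arc in $\{r/L\le d(p,\cdot)\le 2Lr\}$. After $L$ is increased, any two points $x,y$ can also be joined by an arc of diameter at most $Ld(x,y)$.

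We call $X$ \emph{admissible} if it is doubling and annularly linearly connected. An admissible space is proper and locally connected. It has no \emph{local cut points}, which means that no connected open set is disconnected by removing a point. In particular, finite graphs in $X$ have empty interior.

A \emph{limit space} of $X$ is a pointed Gromov--Hausdorff limit of spaces $(X,d/s_i,x_i)$, where $0<s_i\le\diam X$ if $X$ is bounded, and $s_i>0$ is arbitrary otherwise. Limit spaces of admissible spaces are admissible. For all of these facts see~\cite[Section~3]{Ma10}. We call $X$ \emph{uniformly non-planar} if each non-empty open subset of each limit space contains a topologically embedded non-planar graph.

An embedding $f$ is \emph{quasisymmetric} if, for some homeomorphism $\eta$ of $[0,\infty)$, the inequality $d(x,y)\le t\,d(x,z)$ implies $d(fx,fy)\le\eta(t)\,d(fx,fz)$.

The \emph{cone} over a compact space $X$ is ${\rm Con}(X)=X\times(0,\diam X]$ with the metric
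\begin{equation}\label{E:Cone}
\rho\big((z,s),(z',s')\big)=2\log\frac{d(z,z')+\max\{s,s'\}}{\sqrt{ss'}}.
\end{equation}
A quasi-isometric embedding of a hyperbolic group into ${\rm Con}(X)$ induces a quasisymmetric embedding of its boundary into $X$. For a non-elementary hyperbolic group $G$, the space ${\rm Con}(\dee G)$ is quasi-isometric to $G$. See~\cite[Sections~6--8]{BS}.

\subsection{Hyperbolic groups}\label{SS:HG}
Boundaries always carry visual metrics. We say that a group \emph{embeds} in $G$ if it embeds quasi-isometrically. A \emph{carpet group} is a hyperbolic group whose boundary is a Sierpi\'nski carpet, and a \emph{Menger group} is one whose boundary is a Menger curve.

We call a hyperbolic group $G$ \emph{indecomposable} if $\dee G$ is non-empty, connected, and has no local cut points. Equivalently, $G$ is one-ended, is not virtually Fuchsian, and does not split over a two-ended subgroup~\cite{Bow}. The boundary of such a group is admissible~\cite[proof of Corollary~1.2]{Ma10}.

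A hyperbolic group without 2-torsion has a finite hierarchy of splittings over finite and two-ended subgroups in which each terminal group is elementary, virtually Fuchsian, or indecomposable. The terminal groups are quasiconvex. See~\cite[Corollary~2.7]{LT} and~\cite[proof of Corollary~1.2]{CM}. We fix such a hierarchy and call its indecomposable terminal groups the \emph{factors} of $G$.

\subsection{Coxeter groups on complete graphs}\label{SS:Cox}
For $d\ge3$ and $m\ge4$, let
$$
W_{d,m}=\big\langle r_1,\dots,r_d \ \big|\ r_a^2=1,\ (r_ar_b)^m=1 \text{ for } a\neq b\big\rangle .
$$
These groups are hyperbolic, and $W_{3,m}$ acts geometrically on $\H^2$.

The group $W_{4,m}$ is generated by the reflections in the four hexagonal faces of a regular truncated tetrahedron in $\H^3$ with dihedral angle $\pi/m$. Its torsion-free subgroups of finite index are fundamental groups of compact hyperbolic 3-manifolds with non-empty totally geodesic boundary. Its limit set $S_m$ is a Sierpi\'nski carpet and a \emph{Schottky set}: the complementary components are round discs with disjoint closures.

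For $d\ge5$, the group $W_{d,m}$ is a Menger group; see~\cite{DKS}.

\subsection{Statement of results}
Bonk and Kleiner~\cite{BK05} proved that $\H^2$, and hence $W_{3,m}$, embeds in every hyperbolic group that is not virtually free. Mackay~\cite{Ma10} found a Cantor set of disjoint quasi-arcs in the boundary of every indecomposable group, and deduced that its conformal dimension exceeds one. Our main theorem shows that such a boundary always contains the limit set of a Kleinian carpet group.

\begin{theorem}\label{T:Main}
Let $G$ be an indecomposable hyperbolic group. Then $W_{4,m}$ embeds in $G$ for all sufficiently large $m$. In particular, the fundamental group of a compact hyperbolic 3-manifold with non-empty totally geodesic boundary embeds in $G$, and $\dee G$ contains a quasisymmetric copy of the Schottky set $S_m$.

If $\dee G$ is not planar, then for each $d\ge4$ the group $W_{d,m}$ embeds in $G$ for all sufficiently large $m$.
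\end{theorem}

No single value of $m$ works for every $G$. Indeed, $S_m$ has conformal dimension greater than one, while there are carpet groups with conformal dimension arbitrarily close to one~\cite{BoK}. Our embeddings are not equivariant, so the theorem asserts nothing about subgroups. The proof gives no explicit bound on $m$.

Theorem~\ref{T:Main} follows from a statement that involves no group action on the target.

\begin{theorem}\label{T:Metric}
Let $X$ be a compact admissible space and let $d\ge4$. Assume that either $X$ is planar and $d=4$, or $X$ is uniformly non-planar. Then for all sufficiently large $m$ the group $W_{d,m}$ embeds quasi-isometrically in ${\rm Con}(X)$, and $\dee W_{d,m}$ embeds quasisymmetrically in $X$.
\end{theorem}

A finite graph has no $K_3$ minor if and only if it is a forest. It has no $K_4$ minor if and only if its blocks are series-parallel. By Wagner's theorem, the graphs with no $K_5$ minor are assembled from planar graphs and one exceptional graph. The theorem of Bonk and Kleiner is the counterpart of the first statement for hyperbolic groups. The next corollary gives counterparts of the other two.

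\begin{corollary}\label{C:Minor}
Let $G$ be a hyperbolic group without 2-torsion.

\smallskip\no
{\rm (I)} The following are equivalent:
\begin{enumerate}
\item[(a)] no group $W_{4,m}$ embeds in $G$;
\item[(b)] no carpet group embeds in $G$;
\item[(c)] $G$ has no factors;
\item[(d)] the conformal dimension of $\dee G$ is at most one.
\end{enumerate}

\no
{\rm (II)} The following are equivalent:
\begin{enumerate}
\item[(a)] no group $W_{5,m}$ embeds in $G$;
\item[(b)] for some $d\geq5$, no group $W_{d,m}$ embeds in $G$;
\item[(c)] no Menger group embeds in $G$;
\item[(d)] every factor of $G$ has planar boundary;
\item[(e)] every factor of $G$ acts geometrically on a convex subset of $\H^3$.
\end{enumerate}
\end{corollary}

The equivalence of (I)(c) and (I)(d) is due to Carrasco and Mackay~\cite{CM}. The implication from (II)(d) to (II)(e) uses the proof of Cannon's conjecture in the recent preprint~\cite{OAI}. Nothing else in this paper depends on that preprint.

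The sets $S_m$ are very rigid. By~\cite{BKM}, quasisymmetric maps from them onto Schottky sets are M\"obius. Merenkov~\cite{Me} proved a local version for maps between open connected subsets of such limit sets. He deduced that no Julia set and no self-similar square carpet is quasisymmetrically equivalent to one of them. By contrast, the standard examples of both kinds contain almost all of the sets $S_m$.

\begin{corollary}\label{C:Julia}
Let $C\subseteq\hC$ be a Sierpi\'nski carpet whose peripheral circles are uniformly relatively separated uniform quasicircles. Then $C$ contains a quasisymmetric copy of $S_m$ for all sufficiently large $m$. This applies to the standard Sierpi\'nski carpet and to every carpet Julia set of a postcritically finite rational map.
\end{corollary}

To prove Theorem~\ref{T:Metric}, we draw successive cross-sections of the Cayley graph of $W_{d,m}$ in $X$ at geometrically decreasing scales. Each new drawing stretches the edges by bounded factors that we cannot prescribe, and this stretching must not accumulate. We therefore choose each cross-section only after the previous drawing is known. An edge of a cross-section corresponds to a relator polygon, and we advance along that polygon by as many steps as the edge was stretched. For large $m$, the local complexity of the new cross-section is then independent of the stretching.

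Several tools come from earlier work. Splitting arcs by a two-stage compactness argument and then straightening them is Mackay's method~\cite{Ma10}. Our models are fat minors in the sense of~\cite{GP}. The grid in Lemma~\ref{L:Switch} is extracted as in proofs of Halin's grid theorem~\cite{Ha}.

\section{Arcs and models of graphs}\label{S:Models}

\no
We use two known results on arcs.

\begin{theorem}[\cite{Zi,Wh48}]\label{T:Arcs}
Let $Y$ be a connected, locally connected, locally compact metric space.

{\rm (a)} Let $P,Q\subseteq Y$ be disjoint closed sets. Suppose that for every set $F$ of fewer than $n$ points, some component of $Y\setminus F$ meets both $P$ and $Q$. Then there are $n$ disjoint arcs from $P$ to $Q$.

{\rm (b)} If no set of fewer than $n$ other points separates $x$ from $y$, then there are $n$ arcs from $x$ to $y$ that are disjoint apart from their endpoints.
\end{theorem}

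\begin{theorem}[\cite{Tu}, {\cite[Theorem~1.1]{Ma08}}]\label{T:Tukia}
For an admissible space $X$ there are $\alpha\in(0,1]$ and $\lambda\ge1$ with the following property. For every $\epsilon>0$, any two points of a continuum $K$ can be joined, within the $\epsilon$-neighborhood of $K$, by an arc $J$ such that
$$
\diam J[x,y]\le\lambda\, d(x,y)\quad\text{whenever } x,y\in J \text{ and } d(x,y)\le\alpha\epsilon .
$$
\end{theorem}

The cited statement concerns an arc $K$. The version above follows because every neighborhood of $K$ contains an arc joining the two points.

The \emph{cells} of a graph $\Gamma$ are its vertices and edges. A \emph{model} of $\Gamma$ in a metric space assigns to each cell $c$ a continuum $K_c$, called a \emph{piece}. We require that $K_v$ meets $K_e$ when $v$ is an endpoint of $e$, and that all other pairs of pieces are disjoint. The model is \emph{$s$-separated} if those other pairs are at distance at least $s$. It is an \emph{$(A,s)$-model} if, in addition, all pieces have diameter at most $As$.

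Every minor of a topologically embedded graph has a model inside that graph. A planar space contains no model of a non-planar graph. Otherwise we could thicken the pieces to connected open subsets of $\hC$ and draw the graph there.

We will transfer models from a limit space to $X$ as follows. Suppose that $(X,d/s_i,x_i)$ converges to $Y$, and that finitely many continua $E^i_j\subseteq X$ converge to continua $E_j\subseteq Y$. Consider a model in $Y$ in which the $E_j$ are among the vertex pieces. In each other piece take a fine chain of points that includes a common point with each incident piece. Lift these points to $X$, taking points of $E_j$ to $E_j^i$, and join consecutive points by arcs of small diameter.

For large $i$, the result is a model in $X$ that has the $E^i_j$ among its pieces. Its pieces are as close as we wish to those in $Y$. It is $cs_i$-separated, with $c>0$ independent of $i$. We call this \emph{lifting} the model.

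In the next two lemmas, $Y$ is an admissible space.

\begin{lemma}\label{L:Link}
Let $O\subseteq Y$ be open and connected. Let $\beta_1,\dots,\beta_n$ and $\gamma_1,\dots,\gamma_n$ be two families of disjoint arcs, possibly degenerate, all of which meet $O$. Let $a_i\in\beta_i$ and $b_i\in\gamma_i$ be $2n$ distinct points. Then $O\cup\bigcup\beta_i\cup\bigcup\gamma_i$ contains $n$ disjoint arcs from $\{a_1,\dots,a_n\}$ to $\{b_1,\dots,b_n\}$.
\end{lemma}
\no\emph{Proof.}
Choose a continuum in $O$ that meets all $2n$ arcs. It lies in the interior of a locally connected continuum $P\subseteq O$; see~\cite[Chapter~I]{Wh42}. Let $O_0$ be the component of the interior of $P$ that contains it.

The union $T$ of $P$ and the $2n$ arcs is a locally connected continuum. A set $F$ of fewer than $n$ points misses some $\beta_i$ and some $\gamma_j$. Since $Y$ has no local cut points, $\beta_i\cup(O_0\setminus F)\cup\gamma_j$ is connected. Now apply Theorem~\ref{T:Arcs}(a) in $T$.
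\qed

\medskip

An \emph{$(N,k)$-pattern} is a graph $F$ with at most $k$ vertices, together with a map $\tau$ from a subset of $\{1,\dots,N\}$ to the vertices of $F$. Mark $N$ points in order on the boundary of a disc. The pattern is \emph{planar} if $F$, together with an arc from the $j$-th marked point to $\tau(j)$ for each $j$ in the domain of $\tau$, can be drawn in the disc without crossings.

A \emph{realization} of the pattern at points $b_1,\dots,b_N$ is a model of $F$ with the following property. For each $j$ in the domain of $\tau$, the point $b_j$ lies in $K_{\tau(j)}$ and in no other piece.

\begin{lemma}\label{L:Switch}
Let $U\subseteq Y$ be open and connected, and let $O$ and $V$ be disjoint non-empty open subsets of $U$. For all $N$ and $k$ there are disjoint arcs $\gamma_1,\dots,\gamma_N\subseteq U$, with $\gamma_j$ running from a point $b_j\in V$ to $O$, such that the following holds. Every planar $(N,k)$-pattern has a realization at $b_1,\dots,b_N$ that lies in $V$ and meets each $\gamma_j$ at most in $b_j$.
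\end{lemma}
\no\emph{Proof.}
Fix $x\in V$ and integers $n\gg n'\gg N+k$. By Theorem~\ref{T:Arcs}(b), there are $n$ arcs in $U$ from $x$ to $O$ that are disjoint apart from $x$. We call them \emph{spokes}. On the $i$-th spoke choose $b_i\neq x$ so that the segment from $x$ to $b_i$ lies in $V$. Let $\gamma_i$ be the remaining segment.

We construct disjoint connected open sets $R_1,R_2,\dots$ in $V\setminus\{x\}$ that miss all the $\gamma_i$. Each will meet every spoke, and along each spoke all points of $R_{t+1}$ will precede all points of $R_t$. Given the earlier sets, take a connected open neighborhood $V'\subseteq V$ of $x$ that misses their closures and all the $\gamma_i$. We also require $V'$ to miss the part of each spoke beyond its first point in those closures. The set $V'\setminus\{x\}$ is connected, so it contains a continuum that meets every spoke. The next set $R_t$ is a connected neighborhood of this continuum whose closure lies in $V'\setminus\{x\}$.

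A \emph{bridge of level $t$} is an arc in $R_t$ that joins two different spokes and otherwise misses all spokes. For each $t$, the bridges define a graph on the set of spokes. This graph is connected because $R_t$ is arcwise connected. After passing to a subsequence of levels, it is independent of $t$. If $n$ is large, it contains a path with $n'$ vertices or a star with $n'$ leaves. Keep these $n'$ spokes, in their order along the path in the first case.

Any two consecutive kept spokes can be joined by a \emph{rung} that uses only the levels $2t-1$ and $2t$. In the case of a path, the rung is one bridge. In the case of a star, it consists of a bridge of each level and the segment of the central spoke between them. Rungs with different $t$ are disjoint, and they occur along the spokes in the order of $t$.

Take rungs between the pairs $(1,2),(2,3),\dots,(n'-1,n')$, and repeat this sequence $n'$ times. Contracting segments of spokes exhibits the $n'\times n'$ grid as a minor of a graph in $V$. The vertices of its top row contain the points $b_i$ of the kept spokes, and the graph meets each $\gamma_i$ at most in $b_i$.

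Each planar pattern can be drawn in a square with the marked points equally spaced on the top side. Approximate the drawing in a fine grid. This exhibits $F$ as a minor in which the branch set of $\tau(j)$ contains the $j$-th of $N$ equally spaced top vertices. There are finitely many patterns, so one $n'$ works for all of them. The spokes through these $N$ top vertices give the required arcs.
\qed

\section{Refining and straightening models}

\no
A \emph{$k$-refinement} of a graph $\Gamma$ is a graph $H$ with a map $\pi$ from its vertices to those of $\Gamma$. We require that each fiber has at most $k$ elements, and that adjacent vertices have equal or adjacent images.

A \emph{band surface} over $\Gamma$ is a compact surface made of a disc for each vertex and a band for each edge. The bands are attached along disjoint boundary arcs of the appropriate discs, with or without a half-twist. The surface \emph{carries} the refinement $H$ if $H$ can be drawn in it without crossings so that the subgraph spanned by $\pi^{-1}(v)$ lies in the disc of $v$, and every other edge passes once through the appropriate band.

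\begin{proposition}\label{P:Refine}
Let $X$ be admissible. For all $A$, $k$ and $\Delta$ there is $\delta\in(0,1/100)$ with the following property. Let $\Gamma$ be a graph of degree at most $\Delta$ that has an $(A,s)$-model in $X$, where $s\le\diam X$.

{\rm (a)} There is a band surface $\Sigma$ over $\Gamma$ such that every $k$-refinement carried by $\Sigma$ has a $\delta s$-separated model in $X$.

{\rm (b)} If $X$ is uniformly non-planar, then every $k$-refinement has a $\delta s$-separated model in $X$.

In both cases, the pieces of a vertex $y$ and of the edges at $y$ lie in the $s/10$-neighborhood of the union of the pieces of $\pi(y)$, of its edges, and of its neighbors.
\end{proposition}
\no\emph{Proof.}
Attach an arc of diameter $s/100$ to each vertex piece $K_v$. Put $n=\Delta^4k^4$.

\smallskip\no
\emph{Step 1: splitting the edges.} We claim that there is $\delta_1\in(0,1/100)$, depending only on $X$, $A$ and $n$, with the following property. For each edge $e=uv$, the $s/100$-neighborhood of $K_e$ contains continua
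$$
P_{u,j},\quad Z_j,\quad P_{v,j},\qquad 1\le j\le n,
$$
that form, together with $K_u$ and $K_v$, a $\delta_1s$-separated model of $n$ paths of length two from $u$ to $v$. Here the $Z_j$ are the pieces of the middle vertices.

Suppose not. Take counterexamples with $\delta_1\to0$, rescale them by $1/s$, and pass to a limit space $Y$. The limits $K_u$ and $K_v$ are disjoint non-degenerate continua that meet the limit $K_e$. Let $O$ be a connected open set that contains $K_e$ and lies in its $1/200$-neighborhood. It contains infinitely many points of $K_u$ and of $K_v$.

Lemma~\ref{L:Link}, with degenerate arcs, gives $n$ disjoint arcs in $O$ from $K_u$ to $K_v$. Shorten them so that they meet $K_u\cup K_v$ only at their endpoints, and cut each into three subarcs. Lifting this model gives a contradiction.

Doing this for all edges gives a $\delta_1s$-separated model of the graph obtained from $\Gamma$ by replacing each edge with $n$ paths. We call the sets $Z_j$ \emph{strands}.

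\smallskip\no
\emph{Step 2: rewiring at a vertex.} Let $v$ be a vertex and $N=n\deg v$. Let $Z_1,\dots,Z_N$ be the strands of the edges at $v$, and let $P_j$ be the piece that joins $K_v$ to $Z_j$. Let $\Omega_v$ be the $\delta_1s/3$-neighborhood of $K_v\cup\bigcup P_j$.

We claim that, for a uniform $\delta_2>0$, the strands at $v$ can be numbered so that the following holds. For every planar $(N,k)$-pattern $(F,\tau)$, form a graph from $F$ by attaching a pendant vertex $j$ to each $\tau(j)$. This graph has a $\delta_2s$-separated model in which $Z_j$ is the piece of the pendant vertex $j$, and all other pieces lie in $\Omega_v$.

There are finitely many patterns. So, as in Step~1, it suffices to find the numbering and the models for a limit configuration in $Y$, with no bound on the separation. Remove $\bigcup Z_j$ from the open $\delta_1/4$-neighborhood of $K_v\cup\bigcup P_j$, and let $U$ be the component of the remaining set that contains $K_v$.

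In the $\delta_1/4$-neighborhood of $P_j$, take an arc $\beta_j$ that starts on $K_v$ and stops at its first point $a_j$ in $Z_j$. These arcs are disjoint, and $\beta_j\setminus\{a_j\}\subseteq U$. Pick $x\in U\setminus\bigcup\beta_j$. Since $U\setminus\{x\}$ is connected, it contains the closure of a non-empty connected open set $O$ that meets every $\beta_j$. Let $V\subseteq U$ be an open neighborhood of $x$ that misses $O$ and the $\beta_j$.

Lemma~\ref{L:Switch} gives arcs $\gamma_j$ with initial points $b_j$. Lemma~\ref{L:Link} then gives disjoint arcs $\ell_1,\dots,\ell_N$ in $O\cup\bigcup\beta_j\cup\bigcup\gamma_j$. We number the strands so that $\ell_j$ joins $a_j$ to $b_j$. The arc $\ell_j$ meets the strands only in $a_j$. It meets any realization provided by Lemma~\ref{L:Switch} at most in $b_j$. Hence that realization, together with the $\ell_j$ and $Z_j$ for $j$ in the domain of $\tau$, is the required model.

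\smallskip\no
\emph{Step 3: the band surface.} The strands of each edge now have two linear orders, one from each endpoint. By the Erd\H{o}s--Szekeres theorem we can keep $\Delta^2k^2$ of them on which these orders agree or are opposite.

Next we treat the vertices one at a time. Scan the remaining strands at $v$ in order, until a fraction $1/\Delta$ of the strands of some edge has been seen. Keep just those strands for that edge, and discard the strands of the other edges seen so far. Continue the scan for the other edges, with the same quotas. Each edge loses less than one quota at each stage before its own, so every quota is eventually filled.

At the end each edge has $k^2$ strands, and at every vertex the strands of different edges occupy disjoint intervals. Mark the strands in order on the boundary of a disc for each vertex. For each edge, attach a band along its two intervals so that parallel arcs in the band join corresponding marks. This defines $\Sigma$.

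Let $H$ be a $k$-refinement carried by $\Sigma$. At most $k^2$ of its edges pass through any band. Assign distinct strands to them, in the order in which they lie in the band. The part of $H$ in each disc is then a planar pattern, and Step~2 gives a model of it. For an edge of $H$ that passes through a band, take as its piece the union of its strand and the two pendant edge pieces that meet this strand.

The sets $\Omega_v$ are at distance at least $\delta_1s/3$ from each other and from the strands of edges not at $v$. We therefore obtain a model of $H$ with $\delta=\min\{\delta_2,\delta_1/3\}$, and its pieces lie where stated. This proves~(a).

\smallskip\no
\emph{Step 4: the non-planar case.} It is enough to show that, in a limit space $Y$ of a uniformly non-planar space, Lemma~\ref{L:Switch} holds for all patterns. Step~2 then applies to all patterns, and Step~3 assembles a model of any $k$-refinement.

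Let $U,O,V,N,k$ be as in that lemma. We may assume that $V$ is connected. Choose $g$ disjoint non-planar graphs in $V$, where $g$ is large, and join them by arcs to form a connected graph $E\subseteq V$. Add an arc in $U$ from $E$ to $O$ that meets $E$ only at its initial point. We call this arc the tail. Let $\Gamma'$ be a fine subdivision of the resulting graph. It has a model whose pieces are small parts of the embedded graph. This is an $(A',s')$-model for arbitrarily small $s'$ and suitable $A'$.

Apply part (a) in the admissible space $Y$. Up to homeomorphism respecting discs and bands, there are finitely many band surfaces over $\Gamma'$. Hence one of them, $\Sigma'$, works for $k'$-refinements for every $k'$.

The part of $\Sigma'$ over $E$ is connected and contains $g$ disjoint non-planar graphs, so its Euler genus is at least $g$. A crossing in a drawing can be removed with one handle or one cross-cap. So for large $g$ we can draw $K_{N+k}$ in this part of $\Sigma'$, together with $N$ disjoint paths that run from $N$ of its vertices to the disc at the end of the tail. After subdivision, the drawing is a refinement of $\Gamma'$ carried by $\Sigma'$.

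Part (a) now gives a model of $K_{N+k}$ in $V$ and $N$ disjoint continua in $U$ that reach $O$. The $j$-th continuum meets the $j$-th vertex piece and no other piece of this model. Replace it by a nearby arc, and shorten that arc to an arc $\gamma_j$ that meets the model only in its initial point $b_j$.

Given any pattern $(F,\tau)$, assign to each vertex $y$ of $F$ its own vertex among the $k$ remaining vertices of $K_{N+k}$. Merge the piece of that vertex with the pieces of the vertices $j\in\tau^{-1}(y)$ and of the edges that lead to them. Together with the edge pieces that correspond to edges of $F$, this is a realization of the pattern.
\qed

\medskip

Refinement increases the ratio of diameter to separation. The next lemma restores this ratio, at the cost of subdividing edges. We write $H^b$ for the barycentric subdivision of $H$.

\begin{lemma}\label{L:Straight}
Let $X$ be admissible. There are $A$ and $\theta\in(0,1)$, and for each $B$ there is $M$, with the following property. Let $H$ be a cubic graph, and suppose that $H^b$ has a $(B,\sigma)$-model in $X$. Then there is a subdivision of $H$, with each edge divided into at most $M$ edges, that has an $(A,\theta\sigma)$-model.

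The new pieces along a closed edge $e$ of $H$ lie in the $\sigma$-neighborhood of the old pieces along $e$ and along the edges adjacent to $e$.
\end{lemma}
\no\emph{Proof.}
Write $K_v$, $K_e$ and $K_{ve}$ for the pieces of the vertices, edge midpoints and half-edges of $H$. Put
$$
\epsilon=\frac{\sigma}{100L},\qquad \kappa=\lambda(L+1),\qquad t=\theta\sigma=\frac{\alpha\epsilon}{100\kappa}.
$$
All the long arcs below come from Theorem~\ref{T:Tukia} with this $\epsilon$. The word \emph{near} means within distance $\sigma/20$.

For each edge $e=uv$, choose an arc $I_e$ near $K_e$ from a point of $K_e\cap K_{ue}$ to a point of $K_e\cap K_{ve}$.

Let $v$ be a vertex with edges $e_1,e_2,e_3$. Join the corresponding endpoints of $I_{e_1}$ and $I_{e_2}$ by an arc in the $\epsilon$-neighborhood of $K_{ve_1}\cup K_v\cup K_{ve_2}$. Let $J_v$ be a subarc that starts at distance $t$ from $I_{e_1}$, ends at distance $t$ from $I_{e_2}$, and stays at distance at least $t$ from both. Its endpoints are near $K_{ve_1}$ and $K_{ve_2}$, respectively. By connectedness, it comes within $\epsilon$ of $K_v$.

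We can therefore join $I_{e_3}$ to $J_v$ by an arc in the $(L+1)\epsilon$-neighborhood of $K_{ve_3}\cup K_v$. Let $J_v'$ be a subarc that starts at distance $t$ from $I_{e_3}$, ends at distance $t$ from $J_v$, and stays at distance at least $t$ from both.

Any two of the arcs $I_e,J_v,J_v'$ are at distance at least $t$. Join each endpoint of $J_v$ and of $J_v'$ to a nearest point of the arc that it approaches, using an arc of diameter at most $Lt$. We call these short arcs \emph{links}.

The link at $v$ that leads to $I_e$ is near both $K_{ve}$ and $K_e$. The link from $J_v'$ to $J_v$ is near $K_v$. Since the old model is $\sigma$-separated, each link is at distance at least $\sigma/2$ from the other links, and from all long arcs except the two that it joins.

Shorten $I_e$ to the subarc between the two points at which links were attached. Cut $J_v$ in two at the point where the link from $J_v'$ was attached. The resulting arcs, joined by the links, have the incidence pattern of a subdivision of $H$.

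Cut each of these arcs into an odd number of consecutive subarcs with diameters between $\kappa t$ and $4\kappa t$. To do so, cut off subarcs of diameter $\kappa t$ one after another, and merge the last two or three. The even-numbered subarcs are the new edge pieces. The odd-numbered subarcs, other than the first and the last, are vertex pieces. Each link, together with the two or three terminal subarcs attached to it, is also a vertex piece.

If two points of one long arc have an entire subarc between them, their distance is at least $\min\{\alpha\epsilon,\kappa t/\lambda\}=(L+1)t$. Since links have diameter at most $Lt$, the model is $t$-separated. Its pieces have diameter at most $At$, where $A=12\kappa+L$.

The vertex pieces along one edge of $H$ are $t$-separated and lie in a set of diameter at most $20(B+1)\sigma$. The doubling property therefore gives $M$.
\qed

\section{Cross-sections of the Cayley graph}

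\no
The next lemma builds $W_{d,m}$ in response to subdivisions that are prescribed one at a time. The essential point is that the bound $2d^3$ does not depend on $M$ or $m$.

\begin{lemma}\label{L:Grow}
Let $d\ge4$, $M\ge1$ and $m\ge dM+7$. There is a rule that produces connected $(d-1)$-regular graphs $H_0=K_d,H_1,H_2,\dots$ as follows. Given $H_n$ and any subdivision $H_n'$ in which each edge is divided into at most $M$ edges, it produces a $2d^3$-refinement $\pi\colon H_{n+1}\to H_n'$. The following hold for every choice of the subdivisions.

{\rm (a)} Let $\cH$ be the infinite graph obtained from the disjoint union of the $H_n$ by joining each vertex $y$ of $H_{n+1}$ to the vertices of the smallest closed cell of $H_n$ that contains $\pi(y)$. Then $\cH$ is quasi-isometric to $W_{d,m}$.

{\rm (b)} If $d=4$, then each $H_n$ is planar and $3$-connected, and $H_{n+1}$ is carried by the planar band surface over $H_n'$.
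\end{lemma}

The planar band surface in (b) is unique, by Whitney's theorem on embeddings of 3-connected planar graphs.

\medskip
\no\emph{Proof.}
\emph{Patches and moves.} A \emph{patch} is a connected graph with edges labelled by $1,\dots,d$, and with at most one edge of each label at each vertex. For $a\neq b$, consider the subgraph formed by all vertices and the edges labelled $a$ or $b$. We require each of its components to be a cycle of length $2m$ or a path with fewer than $2m$ vertices. The \emph{age} of such a path is its number of vertices.

A pair $(w,a)$ is \emph{free} if the vertex $w$ has no edge labelled $a$. Each of the paths above has two free pairs as its ends. The \emph{frontier} of the patch is the graph whose vertices are the free pairs and whose edges are these paths. It is $(d-1)$-regular. For a patch with one vertex it is $K_d$.

We use two moves. They will be applied only when all resulting ages are below $2m$.

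\smallskip
\emph{Move I}, at a frontier vertex $x=(w,a)$. Add a new vertex to the patch, joined to $w$ by an edge labelled $a$. In the frontier, $x$ is replaced by a copy of $K_{d-1}$ whose edges have age one. Each former edge at $x$ is attached to its own vertex of this copy, and its age increases by one.

\smallskip
\emph{Move II}, at a frontier edge of age $2m-1$. The path has an even number of edges, so its ends $x=(w,a)$ and $y=(w',b)$ have different labels. Add a new vertex, joined to $w$ by $a$ and to $w'$ by $b$. This closes a cycle of length $2m$. In the frontier, $x$ and $y$ are replaced by a copy of $K_{d-2}$ whose edges have age one. Each of its vertices inherits one edge from $x$ and one from $y$, and the ages of these edges increase by one.

\smallskip
Both moves keep the frontier connected. They keep it simple, provided that in Move~II the vertices $x$ and $y$ have no common neighbor.

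\smallskip\no
\emph{The rule.} Suppose that $H_n$ is the frontier of a patch, and that all its ages are at most $2m-5$. First apply Move~I at every vertex $u$ of $H_n$, and let $\pi$ send the resulting copy of $K_{d-1}$ to $u$. We say that this move \emph{belongs} to $u$. The old edges now have ages at most $2m-3$, and no two of them share an end.

Next treat each old edge $e=uv$ separately. All moves made in doing so \emph{belong} to $e$. We insert the subdivision vertices of $e$ one at a time, from $u$ towards $v$. Let $u'$ be the last vertex inserted, with $u'=u$ at the start. Let $F$ be the set of frontier edges between the fibers over $u'$ and over $v$. At the start, $F=\{e\}$.

To insert the next vertex $u''$, apply Move~I at the end over $u'$ of each edge in $F$. Send the new ends of the edges in $F$ to $u''$, and send all other new frontier vertices to $u'$.

Before the first insertion and after each insertion, we check whether $e$ is still a frontier edge and has age at least $2m-4$. The first check is made even if $e$ is not subdivided. If the answer is yes, the age is $2m-4$ or $2m-3$, and we \emph{close} $e$ as follows.

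Apply Move~I at both ends of $e$, and once more at one end if necessary, so that the age becomes $2m-1$. The new vertices stay in the fibers of the vertices they replace. The ends of $e$ now have no common neighbor. Apply Move~II, and send the new copy of $K_{d-2}$ to $v$. From then on, $F$ consists of $d-2$ edges with distinct ends, all created during the present step. The insertions continue with this $F$.

Let $H_{n+1}$ be the frontier after all old edges have been treated. At every stage, adjacent frontier vertices lie over equal or adjacent vertices.

Each move creates fewer than $d$ frontier vertices. Fewer than $2d$ moves contribute to the fiber over a subdivision vertex. At most $1+(d-1)(d+2)$ moves contribute to the fiber over a vertex of $H_n$. Hence all fibers have at most $2d^3$ elements.

At most $dM+4$ moves belong to one old edge. An edge created during the step is aged only by moves that belong to at most two old edges. Its age is therefore at most $2dM+9\le2m-5$. The old edges that were not closed also have age at most $2m-5$. So all moves were legal, and the rule can be iterated.

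\smallskip\no
\emph{Proof of} (a). Let $S$ be the union of all the patches. Every pair that is free at the beginning of a step is filled during that step. Hence each vertex of $S$ has edges of all $d$ labels. Ages stay below $2m$, so all two-label components of $S$ are cycles of length $2m$. The labels thus define a transitive action of $W_{d,m}$ on the vertices of $S$.

Fill each of these cycles with a disc. The resulting complex is simply connected, because Move~I attaches a pendant edge and Move~II attaches a disc along a path. Every closed edge path therefore spells a relation of $W_{d,m}$. So the action is free, and $S$ is the Cayley graph.

Define $g\colon\cH\to S$ by $g(w,a)=w$. If $w$ was added during the step from $H_n$ to $H_{n+1}$, let $c(w)$ be the closed cell of $H_n$ to which that move belongs, and let $h(w)$ be a vertex of $c(w)$. For the initial vertex $w$, let $h(w)$ be any vertex of $H_0$. The rule has the following three properties.

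\begin{enumerate}
\item Adjacent vertices of $H_n$ have $g$-images at distance at most $2m$.
\item The distance from $w$ to $g(u)$ is at most $dM+5+2m$ for each vertex $u$ of $c(w)$.
\item If $(w,a)$ is a vertex of $H_{n+1}$, then $w$ was added during the step from $H_n$ to $H_{n+1}$, and $\pi(w,a)$ lies in $c(w)$.
\end{enumerate}

It follows that $g$ is Lipschitz, and that $g\circ h$ and $h\circ g$ move points a bounded distance.

Now suppose that $w'$ was attached to $w$ by filling the pair $(w,a)$. If $w$ and $w'$ were added during the same step, then the cells $c(w)$ and $c(w')$ are equal or incident. Otherwise $h(w')=(w,a)$, which is within distance two of $h(w)$ by~(3). So $h$ is also Lipschitz, and (a) follows.

\smallskip\no
\emph{Proof of} (b). Let $d=4$. Replace each vertex of a patch by a tetrahedron with vertices colored $1,\dots,4$. For each edge labelled $a$, glue the two tetrahedra along the faces opposite the color $a$. Inductively, the result is a ball, and the frontier is the dual graph of its boundary triangulation. Move~I subdivides a boundary triangle at a new vertex, and Move~II flips an edge.

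The diagonal created by a flip joins the two vertices introduced by the last subdivisions on the two sides of the flipped edge. These vertices are distinct and were not adjacent. The triangulation therefore stays simplicial, and its dual graph is planar and 3-connected.

Finally, all moves of one step can be drawn in a regular neighborhood of $H_n$ in the sphere. Move~I changes the drawing only near one vertex. For an insertion, slide the new ends of the edges in $F$ along these edges into the band, and declare a cross-section of the band to be the disc of $u''$. For Move~II, contract $e$ towards its end over $v$, and split the resulting vertex of degree four in the other way. This proves~(b).
\qed

\section{Proof of Theorem~\ref{T:Metric}}

\no
For a $(d-1)$-regular graph $H$, let $\hat H$ be a cubic graph obtained by replacing each vertex with a path that has $d-3$ vertices. For $d=4$ we have $\hat H=H$.

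If $H$ is a $k$-refinement of $\Gamma$, then $\hat H^b$ is a $3dk$-refinement. Indeed, send the path of $y$ to $\pi(y)$, and send the midpoint of each edge to the image of one of its ends. If $d=4$ and $H$ is carried by a band surface, then so is $\hat H^b$.

We choose the constants in the following order.

\begin{itemize}
\item Take $A$ and $\theta$ from Lemma~\ref{L:Straight}, and put $k=6d^5$.
\item Take $\delta$ from Proposition~\ref{P:Refine} for $A$, $k$ and $\Delta=3$.
\item Take $M$ from Lemma~\ref{L:Straight} for $B=(5A+1)/\delta$.
\end{itemize}

None of these depends on $m$. Let $m\ge2d^2M+7$, so that Lemma~\ref{L:Grow} applies with $2dM$ in place of $M$. Put $s_n=(\theta\delta)^{n+1}\diam X$.

\smallskip\no
\emph{Construction of the models.} We construct graphs $H_n$ as in Lemma~\ref{L:Grow}, subdivisions $\Gamma_n$ of $\hat H_n$ with at most $M$ edges on each edge, and $(A,s_n)$-models of the $\Gamma_n$ in $X$. To start, let $\Gamma_{-1}$ be a single vertex, modelled by a point. Then $\hat H_0^b$ is a $k$-refinement of $\Gamma_{-1}$, and it is carried by a disc if $d=4$.

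Suppose that $\Gamma_n$ has been constructed, where $n\ge0$. Choose a base vertex in each of the paths that replace the vertices of $H_n$. Every edge of $H_n$ then determines a path in $\Gamma_n$ between two base vertices, of length at most $2dM$. Subdivide the edge into that many edges. This gives a subdivision $H_n'$ of $H_n$ that is a $d$-refinement of $\Gamma_n$. For $d=4$ it equals $\Gamma_n$.

Lemma~\ref{L:Grow} now produces $H_{n+1}$. Composing the maps makes $\hat H^b_{n+1}$ a $k$-refinement of $\Gamma_n$. We claim that Proposition~\ref{P:Refine} gives a model of it. In the uniformly non-planar case this is part~(b).

In the planar case, by Lemma~\ref{L:Grow}(b), it suffices to show that the surface $\Sigma$ in part~(a) is planar. Suppose that it is not. The discs of $\Sigma$, together with the bands of a spanning tree of $\Gamma_n$, form a disc $D$. Then either some remaining band is twisted, or two remaining bands have interlaced ends on $\partial D$. In both cases these bands contain two disjoint arcs whose endpoints alternate on $\partial D$.

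Draw a wheel with four rim vertices inside one vertex disc. Join the rim vertices to those four endpoints by disjoint arcs in $D$ that follow the tree. This is a drawing of $K_5$. Place a subdivision vertex on each of the four arcs in each disc that it visits. We obtain a $9$-refinement of $\Gamma_n$ carried by $\Sigma$. Thus $X$ contains a model of a non-planar graph, a contradiction. The claim follows.

The resulting model of $\hat H_{n+1}^b$ is $\delta s_n$-separated, and its pieces have diameter at most $(5A+1)s_n$. Lemma~\ref{L:Straight}, with $\sigma=\delta s_n$, gives $\Gamma_{n+1}$ and its $(A,s_{n+1})$-model. The same two operations produce $\Gamma_0$ from $\Gamma_{-1}$.

\smallskip\no
\emph{The embedding.} Let $X_n$ be the union of the pieces of the model of $\Gamma_n$. We say that $z\in X_n$ \emph{represents} a vertex $y$ of $H_n$ if $z$ lies in a piece along a closed edge of $\hat H_n$ that has an endpoint in the path of $y$. Every vertex is represented, and every point of $X_n$ represents a vertex. There is $C$, independent of $n$, with the following properties.

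\begin{enumerate}
\item[(i)] Points that represent equal or adjacent vertices of $H_n$ are at distance at most $Cs_n$.
\item[(ii)] If two points of $X_n$ are at distance less than $s_n$, then the vertices that they represent are at distance at most $C$ in $H_n$.
\item[(iii)] If $z$ represents a vertex $y$ of $H_{n+1}$, then some point of $X_n$ within $s_n/5$ of $z$ represents a vertex that is at distance at most $C$ in $H_n$ from the vertices of $H_n$ joined to $y$ in $\cH$.
\end{enumerate}

Property (i) follows from the bounds $A$ and $M$. For (ii), note that the two points lie in equal or incident pieces. Property (iii) follows from the last statements of Proposition~\ref{P:Refine} and Lemma~\ref{L:Straight}.

For each vertex $y$ of $H_n$, choose a point $z(y)$ that represents it, and put
$$
\phi(y)=(z(y),s_n)\in{\rm Con}(X).
$$
By (i), (iii) and~\eqref{E:Cone}, the map $\phi\colon\cH\to{\rm Con}(X)$ is Lipschitz.

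For the lower bound, let $y$ and $y'$ be vertices of $H_n$ and $H_{n'}$, and let $r=d(z(y),z(y'))$. Let $j$ be the largest integer with $0\le j\le\min\{n,n'\}$ and $r\le s_j/4$. If there is none, let $j=0$.

Repeated use of (iii) moves each of $z(y)$ and $z(y')$ by less than $s_j/4$ to a point of $X_j$. If $r\le s_j/4$, then (ii) applies to these two points. Otherwise $j=0$, and $H_0$ has diameter one. In both cases,
$$
d_{\cH}(y,y')\le (C+1)(n+n'-2j)+C .
$$
By the choice of $j$, we have $r+\max\{s_n,s_{n'}\}\ge s_{j+1}/4$. Hence~\eqref{E:Cone} gives
$$
\rho(\phi(y),\phi(y'))\ge (n+n'-2j-2)\log\frac1{\theta\delta}-2\log4 .
$$
So $\phi$ is a quasi-isometric embedding. By Lemma~\ref{L:Grow}(a), the group $W_{d,m}$ embeds quasi-isometrically in ${\rm Con}(X)$. The induced boundary map is a quasisymmetric embedding into $X$.
\qed

\section{Proof of Theorem~\ref{T:Main}}

\no
The space $X=\dee G$ is compact and admissible, and ${\rm Con}(X)$ is quasi-isometric to $G$. If $X$ is planar, we apply Theorem~\ref{T:Metric} with $d=4$. It remains to show that a non-planar $X$ is uniformly non-planar.

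By Claytor's theorem~\cite{Cl}, a non-planar locally connected continuum without cut points contains a non-planar graph. Let $E\subseteq X$ be such a graph. It is a proper closed subset of $X$.

The pairs of fixed points of loxodromic elements are dense in $X\times X$; see~\cite{KB}. Given a non-empty open set $U\subseteq X$, choose a loxodromic element with attracting point in $U$ and repelling point outside $E$. A high power of it maps $E$ into $U$.

Every limit space of $X$ is homeomorphic to $X$ or to the complement of a point in $X$~\cite[Section~5]{BK02}. Hence $X$ is uniformly non-planar, and Theorem~\ref{T:Metric} applies for every $d\ge4$. The statements about 3-manifolds and about $S_m$ follow from Subsection~\ref{SS:Cox}.
\qed

\section{Proof of Corollaries~\ref{C:Minor} and~\ref{C:Julia}}

\no
\emph{Proof of Corollary~\ref{C:Minor}.}
We first recall a standard fact. If an indecomposable group embeds in $G$, then the image $E$ of its boundary lies in a translate of the limit set of a factor.

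Consider one splitting in the hierarchy. Every point of the boundary lies in the limit set of a vertex stabilizer, or is the unique point associated with an end of the Bass--Serre tree. Each edge of the tree divides the boundary into two closed sets that meet in at most two points. See~\cite[Section~1]{Bow}.

No finite set separates $E$. So $E$ lies in exactly one of these two sets, and we orient the edge towards it. No vertex has two outgoing edges, since the corresponding sets have finite intersection. If all edges pointed towards an end, then $E$ would be countable. Hence all edges point towards a vertex, and $E$ lies in the limit set of its stabilizer.

Repeating this argument, we reach a conjugate of a terminal group. That group is indecomposable, because $E$ is not homeomorphic to a subset of a circle.

\smallskip
(I) If $G$ has no factors, the fact above shows that no carpet group embeds in $G$. So (c) implies (b), and (b) clearly implies (a). If $G$ has a factor, then Theorem~\ref{T:Main} embeds some $W_{4,m}$ in it, and hence in $G$. So (a) implies (c). The equivalence of (c) and (d) is~\cite[Corollary~1.2]{CM}, together with its proof.

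\smallskip
(II) The Menger curve is not planar, so the fact above shows that (d) implies (c). Clearly (c) implies (a), and (a) implies (b). If some factor has non-planar boundary, then Theorem~\ref{T:Main} embeds $W_{d,m}$ in it for every $d\ge5$ and all large $m$. So (b) implies (d).

Condition (e) implies (d). Conversely, the planar boundary of an indecomposable group is a 2-sphere or a Sierpi\'nski carpet, and every carpet group is a quasiconvex subgroup of a hyperbolic group with 2-sphere boundary~\cite{KK}. By~\cite{OAI}, every hyperbolic group with 2-sphere boundary acts geometrically on $\H^3$. A non-elementary quasiconvex subgroup then acts geometrically on the convex hull of its limit set. So (d) implies~(e).
\qed

\medskip
\no
\emph{Proof of Corollary~\ref{C:Julia}.}
By~\cite[Corollary~1.2]{Bo}, the carpet $C$ is quasisymmetric to a Schottky set $S$. Uniform relative separation is preserved by quasisymmetric maps. So there is $c\in(0,1)$ such that any two complementary discs of $S$ are at distance at least $c$ times the smaller of their diameters. By Theorem~\ref{T:Metric}, it suffices to check that $S$ is annularly linearly connected in the chordal metric.

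Let $p,x,y\in S$, where $x$ and $y$ have distances from $p$ in $[r,2r]$. Let $L$ be large in terms of $c$. Call a complementary disc \emph{bad} if its closure leaves the annulus $\{r/L\le d(p,\cdot)\le2Lr\}$. Put
$$
B_1=\{d(p,\cdot)\le cr/2\},\qquad B_2=\{d(p,\cdot)\ge3r\}.
$$
By separation, all bad discs except at most two lie in $B_1\cup B_2$. Moreover, the closure of at most one complementary disc meets both $B_1$ and $B_2$.

The intersection graph of $B_1$, $B_2$ and the closures of the exceptional discs is therefore a forest, and their pairwise intersections are connected. By Janiszewski's theorem, their union does not separate the sphere.

We can thus join $x$ to $y$ by an arc that avoids $B_1$, $B_2$ and all bad discs. Replace its passages through the other complementary discs by arcs of their boundary circles. The diameters of these discs tend to zero, so we obtain a path in $S$. It lies in the required annulus.

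The hypothesis of the corollary is elementary for the standard carpet. For carpet Julia sets of postcritically finite rational maps it is proved in~\cite{BLM}.
\qed

\end{document}
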